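# Rigidity of the intersection graph for all twistless large-type Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Huang, Osajda and Vaskou on the automorphism group of the intersection graph of a large-type Artin group, and their conjecture on quasi-isometric rigidity. The method also applies to defining graphs with separating vertices or edges. It gives the quasi-isometric classification when there is no separating vertex, and it proves Jones's conjecture that all large-type Artin groups are chunk-rigid.

## 1. Introduction

All defining graphs $\Gamma$ are finite and simplicial, with labels $m_e\ge3$. Write $A_\Gamma$ for the Artin group, $C_\Gamma$ for its Cayley complex, and $\Gamma_{333}$ for the triangle with all labels 3.

The vertices of the *intersection graph* $I_\Gamma$ are the maximal members of the family of infinite cyclic subgroups whose centraliser is not virtually abelian. Two vertices are adjacent if they commute. The group $\operatorname{Aut}(I_\Gamma)$ carries the topology of pointwise convergence.

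We call $\Gamma$ *twistless* if it has at least three vertices, is connected, and stays connected after deleting any vertex or both endpoints of any edge. A *chunk* is a maximal twistless induced subgraph. We call $\Gamma$ *star rigid* if only the identity, among its label-preserving automorphisms, fixes the star of a vertex pointwise.

### Previous results

Huang, Osajda and Vaskou conjectured that $\operatorname{Aut}(I_\Gamma)$ is locally compact exactly when $\Gamma$ is twistless, and that it then equals $\operatorname{Aut}(C_\Gamma)$ [HOV, Conjecture 1.3]. Three classes of twistless graphs had been treated:

* triangle-free graphs, by Crisp [Cr] (see also [HO, HH]);
* graphs with a twistless hierarchy terminating in twistless stars [HOV, Theorem 1.5], in which every edge lies in a triangle;
* graphs with all labels at least 6 [HOV, Theorem 1.6], using work of Blufstein, Martin and Vaskou [BMV].

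For example, a triangular prism with some label below 6 is in none of these classes.

The related conjecture that every large-type Artin group is chunk-rigid is due to Jones [J1]. It is recorded as open in December 2026 in [J2], where the triangle-free case and the case of labels at least 6 are listed as known.

### New results

**Theorem A.** *Let $\Gamma$ have at least three vertices and at least one edge.*

1. *$\operatorname{Aut}(I_\Gamma)$ is locally compact if and only if $\Gamma$ is twistless. If $\Gamma\ne\Gamma_{333}$ is twistless, the natural map $\operatorname{Aut}(C_\Gamma)\to\operatorname{Aut}(I_\Gamma)$ is an isomorphism of topological groups.*
2. *$\operatorname{Aut}(I_\Gamma)$ is discrete if and only if $\Gamma$ is twistless and star rigid. It then contains $A_\Gamma$ with finite index, and for $\Gamma\ne\Gamma_{333}$ it is $A_\Gamma\rtimes(\operatorname{Aut}\Gamma\times\mathbb Z/2)$.*

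This settles [HOV, Conjecture 1.3]. For the graphs omitted by the hypothesis, $I_\Gamma$ has at most one vertex. The exception $\Gamma_{333}$ is necessary: there $A_\Gamma$ has index 12 in $\operatorname{Aut}(C_\Gamma)$ and index 120 in $\operatorname{Aut}(I_\Gamma)$.

The main step holds for arbitrary connected graphs.

**Theorem B.** *Let $\Gamma,\Gamma'\neq\Gamma_{333}$ be connected, and let $\psi\colon I_\Gamma\to I_{\Gamma'}$ be an isomorphism. For every chunk $\Lambda$ of $\Gamma$ and every coset $gA_\Lambda$, there are a chunk $\Lambda'$ of $\Gamma'$ and a bijection $f\colon gA_\Lambda\to hA_{\Lambda'}$ onto a coset such that:*

1. *$f$ extends to an isomorphism of Cayley complexes, and $\Lambda\cong\Lambda'$ as labelled graphs;*
2. *for each $x\in gA_\Lambda$, the map $\psi$ sends $\{\langle xsx^{-1}\rangle : s\in\Lambda\}$ onto $\{\langle f(x)s'f(x)^{-1}\rangle: s'\in\Lambda'\}$.*

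The first application proves [HOV, Conjecture 1.10].

**Theorem C.** *Let $\Gamma\ne\Gamma_{333}$ have at least three vertices.*

1. *Every self-quasi-isometry of $A_\Gamma$ is at bounded distance from an automorphism of $C_\Gamma$ if and only if $\Gamma$ is twistless. In that case every finitely generated group quasi-isometric to $A_\Gamma$ acts properly and cocompactly on $C_\Gamma$.*
2. *Every self-quasi-isometry of $A_\Gamma$ is at bounded distance from a group automorphism if and only if $\Gamma$ is twistless and star rigid. In that case every finitely generated group quasi-isometric to $A_\Gamma$ is virtually isomorphic to it.*

Suppose $\Gamma$ is the union of two subgraphs meeting in an edge $e$ with odd label. An *edge twist* reglues them with $e$ reversed. This does not change the Artin group [BMMN].

**Theorem D.** *Let $\Gamma$ be connected, with at least three vertices and no cut vertex. For any large-type $\Gamma'$, the following are equivalent:*

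1. *$I_\Gamma\cong I_{\Gamma'}$;*
2. *$A_\Gamma$ and $A_{\Gamma'}$ are quasi-isometric;*
3. *they are commensurable;*
4. *they are isomorphic;*
5. *$\Gamma'$ is obtained from $\Gamma$ by edge twists.*

**Theorem E.** *Let $\Gamma,\Gamma'$ be connected, and let $\varphi\colon A_\Gamma\to A_{\Gamma'}$ be an isomorphism. On the vertices of each chunk of $\Gamma$ it has the form $\varphi(s)=h\sigma(s)^\varepsilon h^{-1}$, where $\sigma$ is a label-preserving isomorphism onto a chunk of $\Gamma'$ and $\varepsilon=\pm1$. Consequently, $\operatorname{Out}(A_\Gamma)$ is finite for every twistless $\Gamma$, and every large-type Artin group is chunk-rigid.*

Theorem E removes the hypothesis of chunk-rigidity from [J1, Theorem 1.1] and [J2, Theorem 1.5]. Thus $\operatorname{Out}(A_\Gamma)$ is of type VF for every connected large-type $\Gamma$, and satisfies the Tits alternative for every large-type $\Gamma$.

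If $\Gamma$ is twistless and does not contain $\Gamma_{333}$, Theorem A supplies the hypothesis of [HH, Theorems 10.4 and 10.5], as applied in [HOV, Proposition 6.14]. So every countable group measure equivalent to $A_\Gamma$ is virtually a lattice in $\operatorname{Aut}(C_\Gamma)$, and is virtually isomorphic to $A_\Gamma$ when $\Gamma$ is star rigid.

### Method

The route proposed in [HOV] was to show that twistless graphs are "fundamental" [HOV, Conjecture 1.21]. We disprove that conjecture in Section 7.

Instead we use the cycles that are not mod 2 sums of shorter cycles. We show that each lies in a single fundamental domain of the Deligne complex, and that they are plentiful enough to hold a chunk together. The plan of recognising special cycles and then chunks goes back to Crisp [Cr]. Gauss–Bonnet arguments for polygons of standard trees appear in [Va, BMV]. Comparing adjacent cycles through powers of the Garside element appears in [Cr, BMV, HOV].

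## 2. Preliminaries

Write $A=A_\Gamma$. By van der Lek [vdL], the Artin groups of induced subgraphs embed in $A$, and

$$A_\Lambda\cap A_{\Lambda'}=A_{\Lambda\cap\Lambda'}.\tag{1}$$

A *reflection* is a conjugate of a standard generator. A *line* is a coset $x\langle s\rangle$ with $s$ a vertex of $\Gamma$; its reflection is $xsx^{-1}$. A *block* of type $e$ is a coset $xA_e$ with $e$ an edge. The *height* $\chi\colon A\to\mathbb Z$ is the homomorphism sending every standard generator to 1.

### Blocks

Let $e=ab$ have label $m$. Put $\Delta_e=aba\cdots$ ($m$ letters). The centre of $A_e$ is generated by $z_e=\Delta_e$ for $m$ even, and by $z_e=\Delta_e^2$ for $m$ odd. The generators $a,b$ are conjugate in $A_e$ only if $m$ is odd, and then $\Delta_e$ exchanges them.

For a block $B$ of type $e$, let $L_B$ be the graph whose vertices are the lines in $B$. Each $x\in B$ is an edge joining $x\langle a\rangle$ to $x\langle b\rangle$. We use three known facts.

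**(B1)** $L_B$ has girth $2m$ [AS, Lemma 6]. If $m=3$, the cyclically reduced relators with six syllables are $a^kbab^{-k}a^{-1}b^{-1}$ with $k\ne0$, up to cyclic permutation, inversion and exchanging $a,b$ [Cr, Lemma 39]. So on the edges of a hexagon in $L_B$, the height has exactly one local maximum and one local minimum.

**(B2)** The centraliser of $a$ in $A_e$ is $\langle a,z_e\rangle\cong\mathbb Z^2$ [Cr]. Hence the lines in $A_e$ with reflection $a$ are the sets $\langle a\rangle\Delta_e^k$, and each contains exactly one power of $\Delta_e$. The same holds for $b$. The elements of $A_e$ conjugating $\{a,b\}$ to itself are the powers of $\Delta_e$.

**(B3)** An automorphism of $L_{A_e}$ fixing the vertices $\langle a\rangle$ and $\langle b\rangle$ is the identity or is induced by $a\mapsto a^{-1}$, $b\mapsto b^{-1}$ [Cr, Proposition 40].

**Lemma 2.1.** *A non-backtracking path in $L_B$ between distinct lines with the same reflection has length at least 3. If its length is 3, the height is monotone along it.*

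*Proof.* The reflection $r$ fixes both endpoints and no edge. So the path and its $r$-translate form a non-backtracking closed walk of twice the length, and (B1) gives the bound. For length 3 this walk is a hexagon. If the middle edge of the path were a local maximum or minimum, its translate would be a second one, contradicting (B1). ∎

The next lemma is known [Cr, HH, HOV]. We identify cellular maps that agree on vertices.

**Lemma 2.2.** *Let $\Gamma,\Gamma'$ be connected, each with an edge. A bijection $f\colon A_\Gamma\to A_{\Gamma'}$ extends to an isomorphism $C_\Gamma\to C_{\Gamma'}$ if and only if it induces bijections on lines and on blocks. In that case, for each $x$ there are a label-preserving isomorphism $\sigma_x\colon\Gamma\to\Gamma'$ and a sign $\varepsilon_x$ such that*

$$f(xy)=f(x)\,\theta_x(y)\qquad\text{for all edges $e$ and all } y\in A_e,\tag{2}$$

*where $\theta_x$ is the group isomorphism $s\mapsto\sigma_x(s)^{\varepsilon_x}$.*

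*Proof.* Suppose $f$ preserves lines and blocks. The lines and blocks through $x$ form a copy of $\Gamma$, which defines $\sigma_x$. It preserves labels by (B1). By (B3), formula (2) holds on each $A_e$ with some sign. The signs agree on edges sharing a vertex, hence on all edges. By (2), $f$ preserves edges and 2-cells.

Conversely, 2-cells sharing two consecutive edges lie in the same block. In a block of type $ab$, the cell based at $x$ shares $m-1\ge2$ consecutive edges with the cell based at $xa$, and likewise with the cell based at $xb$. So cellular isomorphisms preserve blocks. Within a block, two edges at a vertex lie on one line exactly when they are not consecutive on a 2-cell. So lines are preserved too. ∎

### The Deligne complex and the graph Θ

The Deligne complex $\mathbb D$ is the order complex of the poset of elements, lines and blocks. It is two-dimensional and CAT(0) [CD]. The link of an element is the barycentric subdivision of $\Gamma$. The link of a line is a complete bipartite graph. The link of a block $B$ is the subdivision of $L_B$. Let $Y\subset\mathbb D$ be the graph spanned by lines and blocks.

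The fixed set $T_r$ of a reflection $r$ is a convex subtree of $Y$, called a *standard tree* [Cr, Lemma 8]. Its vertices are the lines with reflection $r$ and the blocks containing them. Distinct standard trees share no line, so by convexity they meet in at most one block.

Block stabilisers have finite image in the Coxeter group. Therefore:

**(S)** If the images of two reflections in the Coxeter group generate an infinite group, their trees are disjoint. This applies to $xsx^{-1}$ and $xtx^{-1}$ for distinct non-adjacent vertices $s,t$.

Let $\Theta=\Theta_\Gamma$ be the bipartite graph on reflections and blocks in which $r$ is adjacent to $B$ when $B\in T_r$. It has no cycle with four edges. It is connected if $\Gamma$ is.

For $x\in A$, the rule $s\mapsto xsx^{-1}$, $e\mapsto xA_e$ embeds the barycentric subdivision of $\Gamma$ in $\Theta$. Write $[x,\Lambda]$ for the image of a subgraph $\Lambda$. If $\Lambda$ is connected and contains a cycle, then $[x,\Lambda]$ determines both $\Lambda$ and $x$: the types of its blocks give $\Lambda$, and their intersection is $\{x\}$ by (1).

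Homology is taken with coefficients in $\mathbb Z/2$.

**Lemma 2.3.** *The embeddings $[x,\cdot]$ induce an isomorphism $\bigoplus_{x\in A}H_1(\Gamma)\to H_1(\Theta)$.*

*Proof.* The contractible complex $\mathbb D$ is obtained from $Y$ by coning off one copy of $\Gamma$ for each $x\in A$. Hence $H_1(Y)\cong H_2(\mathbb D,Y)\cong\bigoplus_xH_1(\Gamma)$.

Let $\pi\colon Y\to\Theta$ fix blocks and send each line to its reflection. It replaces each tree $T_r$ by a star on the same set of blocks, and different trees meet only in blocks. So $\pi$ is a homotopy equivalence. ∎

### Cited results on the intersection graph

Let $\Gamma$ be connected with at least three vertices. By [HOV, §2.3], the vertices of $I_\Gamma$ have three types:

* **T:** the subgroups $\langle r\rangle$, for reflections $r$ not conjugate to the tip of an even-labelled leaf;
* **D:** the subgroups $x\langle z_e\rangle x^{-1}$, one for each block $xA_e$, with centraliser $xA_ex^{-1}$;
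* **E:** the conjugates of $\langle abcabc\rangle$, for triangles $abc$ with all labels 3. Each has a neighbour of type T.

The vertices of types T and D span the graph $\Theta$ with the excluded reflections removed. These have valence one in $\Theta$, so removing them changes neither cycles nor connectedness.

**(I1)** If $\Gamma,\Gamma'\ne\Gamma_{333}$ are connected, every isomorphism $I_\Gamma\to I_{\Gamma'}$ preserves type E [HOV, Corollary 4.18].

**(I2)** If $\Gamma\ne\Gamma_{333}$ is connected, an automorphism of $I_\Gamma$ fixing all vertices of types T and D is trivial [HOV, Lemma 6.3].

**(I3)** $I_{\Gamma_{333}}$ is the curve graph of the five-punctured sphere [HOV, §3]. It is vertex-transitive and contains pentagons. Its automorphism group is the extended mapping class group [Lu], which contains $A_{\Gamma_{333}}$ with index 120.

No other connected $\Gamma$ has this intersection graph. Indeed, a pentagon forces a vertex of type E, and then (I1) contradicts transitivity.

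We also use two theorems of Huang and Osajda [HO, §10], in the form given in [HOV, Definition 6.1 and Proposition 6.2].

**(Q1)** A quasi-isometry $q\colon A_\Gamma\to A_{\Gamma'}$ induces an isomorphism $q_*\colon I_\Gamma\to I_{\Gamma'}$. Here $q_*(H)$ is the unique vertex at finite Hausdorff distance from $q(H)$.

**(Q2)** Let $\Gamma$ be twistless, and so without leaves. An $(L,K)$-self-quasi-isometry $q$ with $q_*=\mathrm{id}$ moves points by at most a constant depending only on $L,K,\Gamma$.

The natural map in Theorem A is $f\mapsto f_*$. By (2), $f_*$ acts on vertices of type D as $f$ acts on blocks, and sends the reflection of a line $\ell$ to the reflection of $f(\ell)$.

## 3. The relevant cycles of Θ

Cycles in a graph are embedded. A cycle is *relevant* if its class in $H_1$ is not a sum of strictly shorter cycles; the term comes from graph theory [Vi]. By induction on length, relevant cycles span $H_1$.

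A relevant cycle is isometrically embedded, because a shortcut would express it as the sum of two shorter closed walks. In particular it has no chord.

We measure the length of a cycle in $\Theta$ by its number of blocks, so that $[x,\omega]$ has the same length as $\omega$.

**Theorem 3.1.** *The relevant cycles of $\Theta$ are exactly the cycles $[x,\omega]$, with $x\in A$ and $\omega$ a relevant cycle of $\Gamma$.*

*Proof.* Let $\gamma=(r_1,B_1,\dots,r_n,B_n)$ be relevant, so $n\ge3$. Join $B_{i-1}$ to $B_i$ by the geodesic in $T_{r_i}$. Consecutive trees meet only in $B_i$. Non-consecutive trees are disjoint, because $\gamma$ is isometrically embedded. We obtain an embedded loop $\tilde\gamma$ in $Y$ whose image under $\pi$ is homologous to $\gamma$.

*Step 1: a disc diagram.* Take a van Kampen diagram $M\to\mathbb D$ of least area for $\tilde\gamma$. Since $\tilde\gamma$ is embedded, $M$ is a disc. By minimality it is reduced, so vertex links in $M$ map to non-backtracking walks in the links of $\mathbb D$. See [MW] for these facts and for the combinatorial Gauss–Bonnet formula.

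Vertices of $M$ mapping to elements of $A$ are interior. Merge the triangles around each such vertex into one *face* $F$, and call the corresponding element $x_F$. The boundary of $F$ traces a non-backtracking closed walk $\omega_F$ in the copy of $\Gamma$ around $x_F$. Let $k_F\ge3$ be its length in $\Gamma$. In $H_1(\Theta)$ we have

$$\gamma=\sum_F[x_F,\omega_F].\tag{3}$$

*Step 2: curvature.* Give each face the angle $\pi$ at its line vertices and $\pi/3$ at its block vertices. Then $F$ has curvature $-\frac{2\pi}3(k_F-3)$. The curvature of a vertex $v$ is $2\pi$ minus its angle sum if $v$ is interior, and $\pi$ minus its angle sum otherwise.

Let $j(v)$ be the number of face angles at $v$. Call the $n$ boundary vertices $B_i$ the *corners*.

* A line vertex has $j\ge2$ if it is interior, and $j\ge1$ otherwise.
* An interior block vertex has $j\ge6$, by (B1).
* A boundary block vertex other than a corner has $j\ge3$, by Lemma 2.1.
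* A corner has $j\ge1$.

So corners have curvature at most $2\pi/3$, and all other vertices have curvature at most 0. The total curvature is $2\pi$. Hence

$$\sum_F(k_F-3)\le n-3,\tag{4}$$

with equality only if every bound on $j$ above is attained.

Since $\gamma$ is relevant, (3) gives a face $F_0$ such that $\omega=\omega_{F_0}$ is not a sum of cycles of length less than $n$. Thus $k_{F_0}\ge n$. By (4), we have $k_{F_0}=n$, every other face has $k_F=3$, and every bound on $j$ is attained. The walk $\omega$ cannot repeat a vertex, since it would then be a sum of shorter cycles. So $\omega$ is a relevant cycle of $\Gamma$.

We claim that $F_0$ is the only face. By (3), this gives $\gamma=[x_{F_0},\omega]$.

*Step 3: the case $n\ge4$.* Suppose a line vertex $v$ of $F_0$ is interior. It corresponds to a vertex $s$ of $\omega$, with neighbours $t,u$ in $\omega$. Since $j(v)=2$ and $\partial F_0$ is embedded, a face $F\ne F_0$ contains both edges of $\partial F_0$ at $v$. Then $\omega_F$ is a triangle containing the edges $st$ and $su$. So $tu$ is a chord of $\omega$, which is impossible.

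Hence every line vertex of $F_0$ lies on $\partial M$ and has $j=1$. So $\partial F_0=\partial M$, as claimed.

*Step 4: the case $n=3$.* This case is due to Vaskou [Va]; we give a counting version of his sign argument.

All line vertices have valence two, and we suppress them. Then $M$ is tiled by triangles. If it has $p$ interior and $q$ boundary vertices, Euler's formula gives $2p+q-2$ faces.

Suppose there is more than one face. Then no face has three boundary edges, and the faces with two are the three faces at the corners. So $q-3$ faces have a boundary edge, and $2p+1$ faces have none.

Give each face $F$ the height $\chi(x_F)$. Adjacent faces correspond to distinct elements of one line, so their heights differ. If $F$ has no boundary edge, then two of its three neighbours are both higher or both lower than $F$. Thus $F$ is a local extremum among the faces around one of its vertices. By Lemma 2.1, that vertex is interior. By (B1), each interior vertex carries exactly two local extrema. So $2p+1\le2p$, a contradiction. This proves the claim.

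*Step 5: the converse.* Let $\omega$ be relevant in $\Gamma$. If $[x,\omega]$ were not relevant, it would be a sum of shorter relevant cycles. We have shown that these have the form $[y,\omega']$. Projecting to the summand $x$ in Lemma 2.3 would write $\omega$ as a sum of shorter cycles, a contradiction. ∎

Theorem 3.1 also gives a short proof of [HOV, Proposition 5.1].

**Corollary 3.2.** *Let $\Gamma,\Gamma'\ne\Gamma_{333}$ be connected, and suppose $\Gamma$ contains a cycle. Then every isomorphism $\psi\colon I_\Gamma\to I_{\Gamma'}$ preserves the types T, D and E.*

*Proof.* By (I1), $\psi$ restricts to the connected bipartite graphs spanned by types T and D. So it either preserves or exchanges these two types.

For a vertex $v$ on a relevant cycle of $\Theta$, let $R(v)$ be the graph formed by the edges $\{w,w'\}$ such that $w,v,w'$ are consecutive on a relevant cycle. We show that $R(v)$ can be disconnected by deleting one vertex exactly when $v$ is a reflection. This rules out an exchange.

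Let $v$ be a reflection. After translating, $v=a$ and a relevant cycle passes through $A_e,a,A_d$, where $e,d$ are edges at $a$. The vertices $A_d$ and $z_eA_d$ of $R(a)$ are separated in the tree $T_a$ by $A_e$. By Theorem 3.1, adjacent vertices of $R(a)$ contain a common line of $T_a$. Hence $R(a)-A_e$ is disconnected.

Now let $v$ be a block, say $v=A_e$ with $e=ab$ of label $m$. By Theorem 3.1, the edges of $R(v)$ are the pairs $\{xax^{-1},xbx^{-1}\}$ with $x\in A_e$. This graph is connected, since $a,b$ generate $A_e$. By (B2), the neighbours of $a$ are the reflections $a^kba^{-k}$.

Let $w_i$ be the prefix of $abab\cdots$ of length $i$, and put $t_i=w_iw_{i-1}^{-1}$. The reflections $t_1=a,\ t_2=aba^{-1},\dots,\ t_m=b$ are distinct, already in the Coxeter group. Moreover $\{t_i,t_{i+1}\}=w_i\{a,b\}w_i^{-1}$. So $t_2,\dots,t_m$ is a path from $aba^{-1}$ to $b$ avoiding $a$. Its conjugates by powers of $a$ connect all neighbours of $a$. Thus $R(v)-a$ is connected. The same holds for $b$, and hence for every vertex. ∎

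## 4. From cycles to chunks

Let $\mathcal T_\Gamma$ be the bipartite incidence graph between the chunks and the edges of $\Gamma$.

**Lemma 4.1.** *Let $\Gamma$ be connected.*

1. *A relevant cycle of a chunk is relevant in $\Gamma$.*
2. *Distinct chunks share at most one edge.*
3. *If $\Gamma$ has a cut vertex, then $\mathcal T_\Gamma$ is disconnected. If $\Gamma$ has at least three vertices and no cut vertex, then $\mathcal T_\Gamma$ is a tree, and $\Gamma$ is obtained by gluing its chunks along edges according to this tree.*

*Proof.* We use induction on the number of vertices. The statements are clear if $\Gamma$ is twistless or has at most two vertices. Otherwise $\Gamma=\Gamma_1\cup\Gamma_2$, where the $\Gamma_i$ are proper connected induced subgraphs meeting in a vertex or edge $\mu$. Each twistless induced subgraph lies in exactly one $\Gamma_i$. So the chunks of $\Gamma$ are those of $\Gamma_1$ together with those of $\Gamma_2$, which gives (2).

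Sending $\Gamma_2-\mu$ to a vertex of $\mu$ retracts $\Gamma$ onto $\Gamma_1$ without increasing lengths, and symmetrically for $\Gamma_2$. This gives (1).

If $\mu$ is a vertex, then $\mathcal T_\Gamma=\mathcal T_{\Gamma_1}\sqcup\mathcal T_{\Gamma_2}$. If $\Gamma$ has no cut vertex, then $\mu$ is an edge and neither $\Gamma_i$ has a cut vertex. In that case $\mathcal T_\Gamma$ is the wedge of the two trees at $\mu$. This gives (3). ∎

Let $\Lambda$ be twistless, and let $\mu$ be a vertex or an edge of $\Lambda$. Write $\delta\mu$ for the set of edges with exactly one endpoint in $\mu$. A relevant cycle of $\Lambda$ that meets $\mu$ has no chord, so it contains exactly two edges of $\delta\mu$. Call these two edges *linked*.

**Lemma 4.2.** *A function on $\delta\mu$ that agrees on linked edges is constant.*

*Proof.* Suppose not, and let $P$ be a nonempty proper level set. Every relevant cycle has an even number of edges in $P$. Hence so does every element of $H_1(\Lambda)$.

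Choose $d\in P$ and $d'\in\delta\mu\setminus P$. Join their outer endpoints in the connected graph $\Lambda-\mu$, and their inner endpoints in $\mu$. The resulting cycle has exactly one edge in $P$, a contradiction. ∎

**Proposition 4.3.** *Let $\Lambda$ be twistless. Embed its barycentric subdivision in $\Theta_{\Gamma'}$, sending vertices $s$ to reflections $r_s$ and edges $e$ to blocks $B_e$. Suppose that each relevant cycle $\omega$ of $\Lambda$ has image of the form $[h_\omega,\omega']$. Then all the elements $h_\omega$ are equal.*

*Proof.* For each vertex $s$ of a relevant cycle $\omega$, the hypothesis gives a line $\ell_{\omega,s}$ through $h_\omega$ with reflection $r_s$. It is contained in $B_d$ for both edges $d$ of $\omega$ at $s$.

Fix an edge $e=ab$ of $\Lambda$. It lies on a cycle, hence on a relevant cycle $\omega_0$. Let $e'$ be the type of $B_e$, and put $Z=h_{\omega_0}\langle\Delta_{e'}\rangle$. By (B2):

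* $h_\omega\in Z$ for every relevant cycle $\omega$ containing $e$;
* every line in $B_e$ with reflection $r_a$ or $r_b$ contains exactly one element of $Z$.

Let $d\in\delta e$, with endpoint $s\in\{a,b\}$. Then $B_e$ and $B_d$ are distinct vertices of the tree $T_{r_s}$. Define $\zeta(d)$ to be the element of $Z$ in the first line on the geodesic from $B_e$ to $B_d$.

Suppose $d,d'\in\delta e$ are linked by $\omega$. There are two cases.

* If $\omega$ contains $e$, the geodesic defining $\zeta(d)$ is $B_e,\ell_{\omega,s},B_d$. So $\zeta(d)=h_\omega$, and likewise $\zeta(d')=h_\omega$.
* Otherwise $\omega$ meets $e$ in a single vertex $s$. Then $B_d,\ell_{\omega,s},B_{d'}$ is a path in $T_{r_s}$ avoiding $B_e$. So again $\zeta(d)=\zeta(d')$.

By Lemma 4.2, $\zeta$ is constant. By the first case, $h_\omega$ therefore takes a single value $h_e$ on the relevant cycles containing $e$.

Now apply Lemma 4.2 to a vertex $s$ and the function $e\mapsto h_e$ on $\delta s$. This function is constant. Since $\Lambda$ is connected, all the $h_e$ are equal. ∎

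### Proof of Theorem B

We may assume that $\Gamma$ has a chunk, and hence a cycle. By Corollary 3.2, $\psi$ preserves types. It therefore sends relevant cycles of $\Theta_\Gamma$ to relevant cycles of $\Theta_{\Gamma'}$.

Let $\Lambda$ be a chunk and $x\in A_\Gamma$. By Lemma 4.1(1) and Theorem 3.1, each relevant cycle $\omega$ of $\Lambda$ gives a relevant cycle $[x,\omega]$. By Theorem 3.1 for $\Gamma'$, its image has the form $[h_\omega,\omega']$. Relevant cycles cover $\Lambda$, so Proposition 4.3 gives

$$\psi[x,\Lambda]=[y,\Lambda']$$

for some $y\in A_{\Gamma'}$ and some subgraph $\Lambda'\subset\Gamma'$ isomorphic to $\Lambda$ as an unlabelled graph.

By (S), non-adjacent vertices of $\Lambda$ give reflections with no common neighbour in $\Theta_\Gamma$. Hence $\Lambda'$ is induced. It is twistless, so it lies in a chunk $\Lambda''$. The same argument for $\psi^{-1}$ sends $[y,\Lambda'']$ to some $[x_1,\Lambda_1]\supset[x,\Lambda]$, with $\Lambda_1$ twistless and induced. Maximality gives $\Lambda_1=\Lambda$, so $\Lambda''=\Lambda'$.

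Thus $\psi$ induces a bijection $\Psi\colon(x,\Lambda)\mapsto(y,\Lambda')$ between pairs consisting of a group element and a chunk.

Let $s$ be a vertex of $\Lambda$, and choose distinct edges $d,e$ of $\Lambda$ at $s$. Consider the path $xA_d,\ xsx^{-1},\ xA_e$. By Lemma 4.1(2) and equation (1), the pairs whose graph contains this path are exactly those in $x\langle s\rangle\times\{\Lambda\}$. So $\Psi$ maps this set onto a set $y\langle s'\rangle\times\{\Lambda'\}$, where $ys'y^{-1}=\psi(xsx^{-1})$. The same holds for $\Psi^{-1}$.

Any two elements of $gA_\Lambda$ are joined by a chain of such lines. Therefore $\Psi$ restricts to a bijection $f\colon gA_\Lambda\to hA_{\Lambda'}$ that preserves lines and satisfies

$$\psi[x,\Lambda]=[f(x),\Lambda']\qquad(x\in gA_\Lambda).\tag{5}$$

A block $B\subset gA_\Lambda$ contains $x$ exactly when it is a vertex of $[x,\Lambda]$. So (5) gives $f(B)=\psi(B)$, and $f$ is a bijection on blocks. Lemma 2.2, applied to $\Lambda$ and $\Lambda'$, finishes the proof. ∎

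## 5. Proofs of Theorems A and C

For $\Gamma_{333}$, Theorem A follows from (I3), because a countable Polish group is discrete. From now on assume $\Gamma\ne\Gamma_{333}$.

### Twistless graphs

Let $\psi\in\operatorname{Aut}(I_\Gamma)$. The proof of Theorem B, with $\Lambda=\Gamma$, gives $f\in\operatorname{Aut}(C_\Gamma)$ such that $f_*=\psi$ on types T and D. By (I2), $f_*=\psi$.

Each element of $A$ is the intersection of the finitely many blocks containing it. So $f$ is unique, and $f(x)$ depends only on finitely many values of $\psi$. Hence $\psi\mapsto f$ is a continuous bijective homomorphism of Polish groups, and therefore a homeomorphism. Since $C_\Gamma$ is locally finite, these groups are locally compact.

Suppose $\Gamma$ is star rigid. Compare (2) at $x$ and at $xs$, on the groups $A_e$ with $s\in e$. This shows that $\varepsilon_{xs}=\varepsilon_x$, and that $\sigma_{xs}=\sigma_x$ on the star of $s$, hence everywhere. So $\theta_x$ does not depend on $x$, and $f(x)=f(1)\theta_1(x)$. Thus

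$$\operatorname{Aut}(C_\Gamma)=A\rtimes(\operatorname{Aut}\Gamma\times\mathbb Z/2).$$

This group is discrete, and each of its elements is at bounded distance from a group automorphism.

If $\Gamma$ is not star rigid, then $\operatorname{Aut}(C_\Gamma)$ is not discrete [HOV, Lemma 6.4], and so it is uncountable.

Now let $q$ be an $(L,K)$-self-quasi-isometry. There is a unique $f\in\operatorname{Aut}(C_\Gamma)$ with $f_*=q_*$. By (Q2) applied to $f^{-1}q$, the distance from $q$ to $f$ is bounded in terms of $L,K,\Gamma$. So the quasi-isometry group of $A$ is $\operatorname{Aut}(C_\Gamma)$.

A finitely generated group quasi-isometric to $A$ quasi-acts on $A$ properly and coboundedly, with uniform constants. Replace each map by the corresponding $f$. Uniqueness makes the result an action on $C_\Gamma$, and the uniform bound makes it proper and cocompact. If $\Gamma$ is star rigid, this action has finite kernel and its image has finite index in $\operatorname{Aut}(C_\Gamma)$.

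The group $\operatorname{Aut}(A)$ is countable. So it remains only to prove the following.

**Proposition 5.1.** *Suppose $\Gamma$ has at least three vertices and is not twistless. Then the quasi-isometry group of $A$ is uncountable, and some quasi-isometry is not at bounded distance from any automorphism of $C_\Gamma$. If $\Gamma$ has an edge, then $\operatorname{Aut}(I_\Gamma)$ is not locally compact.*

*Proof.* We localise the twists used in [HOV, Proposition 6.8].

First let $\Gamma$ be connected. Write $A=A_{\Gamma_1}*_{A_\mu}A_{\Gamma_2}$, with $\mu$ as in Lemma 4.1, and let $z$ generate the centre of $A_\mu$. Deleting the base edge of the Bass–Serre tree leaves two $z$-invariant subtrees $H_1\ni A_{\Gamma_1}$ and $H_2\ni A_{\Gamma_2}$.

Define $\tau(x)=zx$ if the edge $xA_\mu$ lies in $H_2$, and $\tau(x)=x$ otherwise. If two adjacent elements fall under different rules, one of them lies in $A_\mu$, where $zx=xz$. So $\tau$ and its inverse are Lipschitz.

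Every vertex of $I_\Gamma$ is conjugate into the Artin group of a complete subgraph, so it fixes a vertex of the tree. The automorphism $\tau_*$ fixes those that fix a vertex of $H_1$. It conjugates by $z$ those that fix a vertex of $H_2$.

Some block has an infinite $\tau_*$-orbit:

* If $\mu$ is an edge, take $A_d$ for another edge $d$ of $\Gamma_2$. By (1), it contains no nontrivial power of $z$.
* If $\mu=a$ is a vertex, take $bA_{ac}$, where $b\in\Gamma_2$ and $c\in\Gamma_1$ are neighbours of $a$. If $a^k$ stabilises this block, then $b^{-1}a^kb\in\langle a\rangle$ by (1). So $k=0$ by (B1).

The subtrees $gH_2$, for $g\in A_{\Gamma_1}/A_\mu$, are pairwise disjoint and infinite in number. So any finite set of vertices of $I_\Gamma$ is fixed by some conjugate $g\tau_*g^{-1}$, and this conjugate has an infinite orbit. Hence no neighbourhood of the identity in $\operatorname{Aut}(I_\Gamma)$ is compact. Also, any set of the maps $g\tau g^{-1}$ can be applied simultaneously, with the same Lipschitz constant. This gives uncountably many quasi-isometry classes.

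Choose a path $b,a,c$ in $\Gamma$, and a conjugate of $\tau_*$ fixing the blocks $A_{ab}$, $A_{ac}$ and $bA_{ac}$. An automorphism of $C_\Gamma$ inducing it would preserve the lines $\langle a\rangle$ and $b\langle a\rangle$. By (B1), exactly one edge joins these lines. So the automorphism would fix $1$, and would have finite orbits on blocks. This is a contradiction.

Now let $\Gamma$ be disconnected. Write $A=A_1*A_2$, with standard generators $a\in A_1$ and $b\in A_2$. For a set $P$ of odd positive integers, exchange the syllables $a$ and $a^2$ wherever they occur in a position in $P$ of the free product normal form. These maps are bi-Lipschitz. Their values on the elements $(ab)^n$ show that they are pairwise at infinite distance. When $P$ contains all odd positive integers, $(ab)^n$ is sent to $(a^2b)^n$. The lengths are $2n$ and $3n$, so this map is not close to an isometry.

Finally, $I_\Gamma$ is the disjoint union of the intersection graphs of the conjugates of $A_1$ and $A_2$. If $\Gamma$ has an edge, then $I_\Gamma$ has infinitely many isomorphic components. Permuting them shows that $\operatorname{Aut}(I_\Gamma)$ is not locally compact. ∎

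## 6. Proofs of Theorems D and E

**Proof of Theorem D.** We have (5)⇒(4) by [BMMN]. The implications (4)⇒(3)⇒(2) are clear, and (2)⇒(1) is (Q1).

Let $\psi\colon I_\Gamma\to I_{\Gamma'}$ be an isomorphism. Since $I_\Gamma$ is connected and infinite, $\Gamma'$ is connected and has at least three vertices. By the remark after (I3), we may assume that neither graph is $\Gamma_{333}$.

By the proof of Theorem B, $\psi$ induces an isomorphism between the incidence graphs of blocks and chunk cosets $gA_\Lambda$. For $\Gamma$, this graph is the union of the translates of the tree $\mathcal T_\Gamma$. The translates by $x$ and $xs$ meet, so it is connected. Hence the graph for $\Gamma'$ is connected, and so is its quotient $\mathcal T_{\Gamma'}$. By Lemma 4.1(3), $\Gamma'$ has no cut vertex and $\mathcal T_{\Gamma'}$ is a tree.

For an edge $e$ of $\Gamma$, let $e'$ be the type of $\psi(A_e)$. For a chunk $\Lambda$, write $\psi[1,\Lambda]=[h_\Lambda,\Lambda']$. This gives a label-preserving isomorphism $\sigma_\Lambda\colon\Lambda\to\Lambda'$, with $\sigma_\Lambda(e)=e'$ for each edge $e$ of $\Lambda$.

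The resulting map $\mathcal T_\Gamma\to\mathcal T_{\Gamma'}$ is locally bijective. At a chunk this is clear. At an edge $e$ it holds because $\psi$ matches the chunk cosets containing $A_e$ with those containing $\psi(A_e)$. So the map is an isomorphism of trees.

If $e=ab$ lies in two chunks $\Lambda,\Lambda_1$, then $\sigma_\Lambda(a)$ and $\sigma_{\Lambda_1}(a)$ are conjugate by $h_\Lambda^{-1}h_{\Lambda_1}\in A_{e'}$. So they are equal when $m_e$ is even. Thus $\Gamma$ and $\Gamma'$ consist of the same labelled chunks, glued along the same tree, and the gluings differ only by reversing edges with odd label. Each such reversal is an edge twist. ∎

**Proof of Theorem E.** If one graph is $\Gamma_{333}$, both are, and the formula is [Va, Theorem A]. Otherwise apply Theorem B to the isomorphism $\psi$ induced by $\varphi$ and to the coset $A_\Lambda$. Put $h=f(1)$. Since $\psi[x,\Lambda]=\varphi(x)\cdot\psi[1,\Lambda]$, equation (5) gives $f(x)=\varphi(x)h$. Formula (2) at $x=1$ then reads $\varphi(s)h=h\sigma(s)^\varepsilon$, as required.

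In particular, for twistless $\Gamma$, the group $\operatorname{Out}(A_\Gamma)$ is a quotient of $\operatorname{Aut}\Gamma\times\mathbb Z/2$.

It remains to check Jones's definition [J2, Definition 2.34]. He also counts as chunks the edges that lie in no chunk in our sense. For connected $\Gamma$, *chunk-rigid* means that:

1. isomorphisms to Artin groups match the conjugates of the chunk subgroups; and
2. each chunk, other than an even edge, has an Artin group with finite outer automorphism group.

A general Artin group is chunk-rigid if its one-ended free factors are.

If $\Gamma$ is a tree, chunk-rigidity is known [J2, Proposition 2.37]. So assume $\Gamma$ is connected and contains a cycle. Every defining graph of $A_\Gamma$ is then connected, and is of large type by [MV].

Condition 2 was proved above for our chunks, and is classical for odd edges (see [J1, §2]). Condition 1 for our chunks follows from the formula, applied to $\varphi$ and $\varphi^{-1}$. Finally, let $e$ be an edge in none of our chunks. By Corollary 3.2, $\varphi$ sends $A_e$, the centraliser of $z_e$, to the stabiliser of the block $\psi(A_e)$. By the proof of Theorem B, this block lies in no chunk coset. So its type is again an edge in none of our chunks. ∎

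## 7. Twistless graphs need not be fundamental

Consider distinct infinite standard trees indexed by the vertices of $\Gamma$. Suppose two of them meet exactly when their indices are adjacent, and that the intersection points are distinct. The graph $\Gamma$ is *fundamental* [HOV, Definition 5.10] if, for every such family, there is a unique $x\in A$ lying in all the intersection blocks and in a line of each tree.

**Proposition 7.1.** *Let $m\ge4$ and $k=4m-7$. Let $\Gamma$ consist of a square with consecutive vertices $a,c,b,d$, together with a path from $a$ to $b$ with $k$ interior vertices. Give every edge the label $m$. Then $\Gamma$ is twistless but not fundamental.*

*Proof.* Twistlessness is immediate. The Coxeter group of the square acts on $\mathbb H^2$, with fundamental domain a quadrilateral $P$ whose angles are $\pi/m$. Let $X$ be the set of the $2m-2$ prefixes of $caca\cdots$ and $cbcb\cdots$ of length at most $m-1$.

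The tiles $xP$, for $x\in X$, are glued in a tree pattern along $2m-3$ edges. Their union $Q$ has angle $\pi$ at both ends of the side $c$ of $P$. All its other angles are $\pi/m$ or $2\pi/m$. So $Q$ is a convex polygon with $4m-4$ sides and no obtuse angle.

If the side $s$ of $xP$ lies on $\partial Q$, assign to it the reflection $xsx^{-1}\in A_\Gamma$. At each straight angle, the braid relation shows that the two edges receive the same reflection. So the sides of $Q$ carry distinct reflections $d,a,r_1,\dots,r_k,b$, in cyclic order. The trees of consecutive sides meet, in the block corresponding to their common vertex. The tree $T_c$ meets $T_a$ and $T_b$.

By (S), to exclude any other intersection it suffices to show that the corresponding geodesics in $\mathbb H^2$ are disjoint.

* Non-adjacent sides of a convex hyperbolic polygon without obtuse angles lie on disjoint geodesics. This applies to $Q$, and to the sides $c,d$ of $P$.
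* The geodesics of $r_2,\dots,r_{k-1}$ lie strictly between those of $a$ and $b$. There the geodesic of $c$ runs through the interior of $Q$, which they avoid.
* The geodesics of $r_1$ and $c$ cross that of $a$ at different points, with equal corresponding angles. So they are disjoint. The same argument applies to $r_k$ and $c$, using $b$.

Thus the infinite trees of $a,b,c,d,r_1,\dots,r_k$ intersect in the pattern of $\Gamma$. Their intersection points are distinct because $\Gamma$ has no triangle.

By (1), the only element in all four blocks of the square is $1$. If $\Gamma$ were fundamental, $r_1$ would therefore be a standard generator. But $r_1$ lies in the Artin group of the square and differs from $a,b,c,d$. ∎

These examples include graphs with all labels at least 6. So the derivation of [HOV, Theorem 1.6] through fundamental graphs needs amending. Its conclusion is contained in Theorem A.
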